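\documentclass[a4paper,UKenglish,thm-restate]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{mathtools}

\title{The Hardness of Refuting Random 3-CNF with OBDDs}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}

\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\var}{\mathit{var}}
\newcommand{\odd}{\mathit{odd}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\OBDD}{\mathrm{OBDD}}

\begin{document}

\maketitle

\begin{abstract}
We prove exponential lower bounds on OBDD refutations of random $k$-CNF formulas with $n$ variables and $\delta n$ clauses, for all constants $k\geq 3$ and $\delta>0$. The variable order may depend on the formula. With high probability, tree-like refutations with conjunction and weakening have size $2^{\Omega(\sqrt n)}$. Symbolic quantifier elimination needs size $2^{\Omega(n)}$, and so do dag-like refutations with conjunction and reordering. This answers a question asked by Segerlind in 2007, for tree-like refutations and for explicit OBDD construction. The main step is a lower bound on the cost of finding a falsified clause when the variables are split into constantly many small blocks. It also shows that tree-like cutting planes refutations of random 3-CNF have $2^{\Omega(n/\log n)}$ lines, whatever their coefficients.
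\end{abstract}

\section{Introduction}

Ordered binary decision diagrams (OBDDs) can be conjoined, projected and compared in polynomial time, and this makes them a natural tool for deciding satisfiability. The simplest method, \emph{explicit construction}, conjoins the clauses of a CNF formula until one OBDD remains. \emph{Symbolic quantifier elimination} also projects out variables that are no longer needed~\cite{PV05}. Atserias, Kolaitis and Vardi~\cite{AKV04} turned these methods into a proof system. The system is strong: it has short refutations of the pigeonhole principle and of inconsistent systems of parity constraints. Exponential lower bounds for it are known on formulas designed for the purpose~\cite{Krajicek08,Segerlind07}.

Much less is known about random formulas. In 2007, Segerlind~\cite{Segerlind07} asked: ``What can be said about the expected size of a (tree-like) OBDD refutation of a random 3-CNF? This is open even for the explicit OBDD construction method.'' There are two difficulties. The variable order can be chosen after the formula is drawn. Moreover, the usual source of hardness in a random 3-CNF is the system of parity constraints that implies it, and OBDDs refute that system easily.

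\subparagraph*{Contributions.}
We consider $\calF_k(n,\delta n)$, the uniform distribution on $k$-CNFs with $n$ variables and $\delta n$ clauses. These formulas are unsatisfiable with high probability when $\delta>2^k\ln 2$. We write $\OBDD(\land,w)$ for the system with conjunction and weakening, and $\OBDD(\land,r)$ for the system with conjunction and reordering. Both are defined in Section~\ref{sec:bounds}. Our main result is the following. Statements marked $(\star)$ are proved in the appendix.

\begin{restatable}[Hardness of random CNF for OBDD refutations]{theorem}{mainTheorem}\label{thm:main}
Let $k\geq3$, $\delta>0$ and $F\sim\calF_k(n,\delta n)$. There is a constant $c>0$ such that, with probability tending to $1$, the following hold for all variable orders simultaneously.
\begin{enumerate}[(I)]
\item Every tree-like $\OBDD(\land,w)$ refutation of $F$ has size at least $2^{c\sqrt n}$.
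\item Every refutation of $F$ by symbolic quantifier elimination contains an OBDD with at least $2^{cn}$ nodes.
\item Every $\OBDD(\land,r)$ refutation of $F$, tree-like or not, contains an OBDD with at least $2^{cn}$ nodes.
\end{enumerate}
\end{restatable}

The bounds (II) and (III) are optimal up to the value of $c$. Parts (I) and (II) come from a statement that does not mention OBDDs (Theorem~\ref{thm:norm}). That statement also gives a linear bound on the deterministic multiparty communication needed to find a falsified clause, and a bound of $2^{\Omega(n/\log n)}$ for tree-like cutting planes (Corollary~\ref{cor:other}). We do not obtain a bound for dag-like refutations with weakening.

\subparagraph*{Related work.}
The closest result is by Friedman and Xu~\cite{FX13}, who proved exponential bounds for two restricted OBDD systems. Their bound for random 3-CNF requires a predetermined variable order. Their other bound is for random 3-XOR and requires a fixed order for processing the clauses. Lower bounds with reordering are known for structured families such as Tseitin and pigeonhole formulas~\cite{IKRS20,BIKRS21,dCM22,BM26}. For cutting planes and for communication, the results of~\cite{FPPR22,HP17,Sokolov24,RSSY25} concern random formulas of width $\Theta(\log n)$. At constant width, a falsified clause is easy to find with randomized communication, which rules out the usual route to tree-like bounds (see~\cite[Section~6]{dREGR26}).

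We start from an idea of de Colnet, Laarman and Lee~\cite{dCLL26}, who bound the OBDD size of satisfiable random 2-CNFs. They take a matching of clauses across a cut of the order and thin it out until its solutions extend to the rest of the formula. This yields a fooling set. We prove (III) by applying this idea to every line of a refutation. For (I) and (II) we again use local changes that the rest of the formula tolerates. As the formula has no solutions, we make these changes in the pseudo-solutions of Grigoriev~\cite{Grigoriev01} and Schoenebeck~\cite{Schoenebeck08}.

Other ingredients have precedents too. Linear functionals that nearly vanish on falsified axioms are the pseudo-measures of~\cite{dRPR23,dREGR26}. Freeing a variable by satisfying its clauses with other variables appears in~\cite{Sokolov20}. The principle that noise makes product functions behave like polynomials of low degree is used in~\cite{HLV18}.

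\section{Known Properties of Random CNF}\label{sec:known}

All formulas are over $X=\{x_1,\dots,x_n\}$. We identify a CNF with its set of clauses. In a $k$-CNF, every clause has $k$ literals on distinct variables. For a set $J$ of clauses, $\var(J)$ is the set of variables occurring in $J$. A clause \emph{meets} $Y\subseteq X$ if one of its variables is in $Y$, and $F[Y]$ is the set of clauses of $F$ with all their variables in $Y$. We write $\overline C$ for the $0/1$-valued function that equals $1$ when the clause $C$ is falsified. Logarithms are in base $2$. \emph{With high probability} (w.h.p.) means with probability tending to $1$, and $n$ is always assumed large enough.

\subsection{Sparsity}

Let $\calH_k(n,m)$ be the distribution of $m$ independent uniform clauses of width $k$. For $k\geq3$ and $m=\delta n$, a clause is repeated with probability $O(m^2/n^k)=o(1)$. Conditioned on no repetition, the distribution is $\calF_k(n,m)$. So the same properties hold w.h.p.\ in both models.

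The \emph{incidence graph} of $F$ is the bipartite graph that joins each clause to its variables. We call $F$ \emph{$(r,\eta)$-sparse} if $|\var(J)|\geq(2-\eta)|J|$ for every $J\subseteq F$ with $|J|\leq r$. The next lemma collects standard first-moment estimates, of a kind that goes back to~\cite{CS88}.

\begin{restatable}[$\star$]{lemma}{randomProperties}\label{lem:random}
Let $k\geq3$, $\delta>0$ and $F\sim\calH_k(n,\delta n)$.
\begin{enumerate}[(a)]
\item For every $\eta\in(0,1)$ there is $a>0$ such that $F$ is $(an,\eta)$-sparse w.h.p.
\item For every $\varepsilon>0$ there is $\beta>0$ such that, w.h.p., every set of at most $\beta n$ variables is met by at most $\varepsilon n$ clauses.
\item For every constant $\ell$, w.h.p.\ the incidence graph has at most $\sqrt n$ cycles of length at most~$\ell$.
\end{enumerate}
\end{restatable}

\subsection{The Parity Pseudo-Expectation}\label{sec:pseudo}

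Let $F$ be an $(r,1/10)$-sparse 3-CNF, where $r\geq 200$ is an integer, and let $d=r/10$. A clause is \emph{odd} under an assignment if one or three of its literals are true. For $S\subseteq X$ let $\chi_S(z)=(-1)^{\sum_{v\in S}z(v)}$. Each clause $C$ has a sign $b_C\in\{-1,1\}$ such that $C$ is odd under $z$ exactly when $\chi_{\var(C)}(z)=b_C$.

For $J\subseteq F$, let $b_J=\prod_{C\in J}b_C$ and let $\partial J$ be the set of variables that occur in an odd number of clauses of $J$. At least $2|\var(J)|-3|J|$ variables occur exactly once in $J$. Hence
\begin{equation}\label{eq:boundary}
|\partial J|\geq\tfrac45|J|\qquad\text{whenever }|J|\leq r.
\end{equation}

Every $f:\{0,1\}^X\to\mathbb C$ is a unique linear combination of the $\chi_S$, and its \emph{degree} is the largest $|S|$ used. Define a linear functional $\pE$ by
\[
\pE[\chi_S]=\begin{cases}b_J&\text{if }S=\partial J\text{ for some }J\subseteq F\text{ with }|J|\leq r/4,\\0&\text{otherwise.}\end{cases}
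\]
The set $J$ is unique, by (\ref{eq:boundary}) applied to the symmetric difference of two candidates. In particular, $\pE[1]=1$.

\begin{restatable}[$\star$, \cite{Grigoriev01,Schoenebeck08}]{lemma}{positivity}\label{lem:psd}
If $f$ has degree at most $d$, then $\pE[|f|^2]\geq0$.
\end{restatable}

\section{Lower Bounds on OBDD Refutations}\label{sec:bounds}

An OBDD is a directed acyclic graph with one source and with sinks labeled $0$ or $1$. Every other node tests a variable and has one outgoing edge for each value. Along every path, the tested variables increase strictly in a given \emph{variable order}. An assignment selects a path, and the last node of the path gives the computed value. The size of an OBDD is its number of nodes.

\begin{definition}[Refutations]
A \emph{semantic refutation} of $F$ is a sequence of Boolean functions on $X$, called lines, that ends with the constant $0$. Each line is a clause of $F$ or is implied by the conjunction of one or two earlier lines, its premises. The refutation is \emph{tree-like} if no line is used twice as a premise. Its \emph{leaves} are the lines introduced as clauses.
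\begin{itemize}
\item In an $\OBDD(\land,w)$ refutation, all lines are given as OBDDs with one common order.
\item In an $\OBDD(\land,r)$ refutation, each line is an OBDD with its own order. It computes a clause of $F$, or the conjunction of two earlier lines that have the same order, or the same function as an earlier line.
\end{itemize}
The \emph{size} of these refutations is the sum of the sizes of their OBDDs.
\end{definition}

Symbolic quantifier elimination chooses an order and starts with a pool that holds one OBDD for each clause. A step replaces two members of the pool by their conjunction, or existentially quantifies a variable that occurs in only one member. The steps may be scheduled in any way. A run that reaches $0$ is a tree-like $\OBDD(\land,w)$ refutation with at most $|F|$ leaves.

\subsection{Refutations without Weakening}

We begin with (III), which has the shortest proof. Every line of an $\OBDD(\land,r)$ refutation computes a subformula $J\subseteq F$. Call $J$ \emph{thin} if $|\var(J')|\geq1.9|J'|$ for all $J'\subseteq J$, with no limit on the size of $J'$. By Hall's theorem, the clauses of a thin formula can be matched to distinct variables, so thin formulas are satisfiable. We will show that small OBDDs only ever produce thin formulas.

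The \emph{ball} of a clause is the subgraph of the incidence graph of $F$ induced by the nodes at distance at most $3$ from it. A clause is \emph{$\Delta$-regular} if its ball is a tree and every variable in the ball occurs in at most $\Delta$ clauses of $F$.

\begin{restatable}[$\star$]{lemma}{fewIrregular}\label{lem:regular}
Let $k\geq3$, $\delta>0$ and $F\sim\calH_k(n,\delta n)$. For every $\varepsilon>0$ there is $\Delta$ such that, w.h.p., all but $\varepsilon n$ clauses are $\Delta$-regular.
\end{restatable}

The next two lemmas follow the pattern of~\cite{dCLL26}. Here the subformula is chosen by the refutation and is not random, so we prove extendability deterministically.

\begin{lemma}\label{lem:extend}
Let $J\subseteq F$ be thin, and let $H\subseteq J$ consist of $\Delta$-regular clauses with pairwise disjoint balls. Then every assignment to $\var(H)$ that satisfies $H$ extends to one that satisfies $J$.
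\end{lemma}
\begin{proof}
Apply Hall's theorem to $19$ copies of each clause of $J$ and $10$ copies of each variable. It follows that each clause can spread a weight of $1$ over its variables so that no variable receives more than $10/19$ in total.

Consider a clause of $J\setminus H$ that meets $\var(H)$. It lies in the ball of exactly one clause of $H$, and it has exactly one variable in $\var(H)$. Move the weight it puts on that variable, in equal parts, to its $k-1\geq2$ other variables. The balls are disjoint trees, so each variable gains weight from at most one clause. Now $J\setminus H$ puts no weight on $\var(H)$ and at most $15/19$ on any other variable. Hall's condition follows, so $J\setminus H$ can be matched into $X\setminus\var(H)$. Satisfy each of these clauses with its matched variable.
\end{proof}

A \emph{cut} of an order splits it into a prefix and a suffix. A clause \emph{crosses} the cut if it meets both.

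\begin{lemma}\label{lem:fooling}
Suppose a thin $J\subseteq F$ is computed by an OBDD of size $s$. Then every cut of its order is crossed by at most $(k\Delta)^3\log s$ of the $\Delta$-regular clauses of $J$.
\end{lemma}
\begin{proof}
If the balls of two $\Delta$-regular clauses intersect, the clauses are joined by a walk of length $6$ whose variables have degree at most $\Delta$. At most $(k\Delta)^3$ such walks start at a given clause. So from $t$ regular clauses that cross the cut we can greedily select $H=\{C_1,\dots,C_h\}$ with disjoint balls and $h\geq t/(k\Delta)^3$.

In each $C_i$, pick a literal $\ell_i$ from the prefix and a literal $\ell'_i$ from the suffix. For $I\subseteq[h]$, Lemma~\ref{lem:extend} gives a model $\alpha_I$ of $J$ in which the only true literal of $C_i$ is $\ell_i$ if $i\in I$, and $\ell'_i$ if $i\notin I$. If $i\in I'\setminus I$, then the prefix of $\alpha_I$ followed by the suffix of $\alpha_{I'}$ falsifies $C_i$. So the prefixes of $\alpha_I$ and $\alpha_{I'}$ lead to different nodes. Thus $s\geq2^h$.
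\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (III)]
By Lemmas~\ref{lem:random} and~\ref{lem:regular}, there are constants $a,\beta,\Delta$ such that the following hold w.h.p. The formula is $(an,1/20)$-sparse. Every set of at most $\beta n$ variables is met by at most $an$ clauses. All but $an/100$ clauses are $\Delta$-regular. Let $p=\lceil2/\beta\rceil$ and $c=a/(200p(k\Delta)^3)$.

Suppose all OBDDs of a refutation have size at most $2^{cn}$. We show by induction that every line computes a thin subformula, which is impossible for the last line. A single clause is thin, and reordering does not change the subformula. So let $J=J_1\cup J_2$, where $J_1$ and $J_2$ are thin and their OBDDs have the same order. Split this order into $p$ intervals of at most $\beta n$ variables. By Lemma~\ref{lem:fooling}, the number of clauses of $J$ that do not lie inside one interval is at most
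\[
an/100+2p(k\Delta)^3cn=an/50.
\]
Let $J'\subseteq J$. If $|J'|\leq an$, then $|\var(J')|\geq1.95|J'|$ by sparsity. Otherwise at least $0.98|J'|$ clauses of $J'$ lie inside intervals. Each interval contains at most $an$ clauses, so sparsity applies to each interval separately. Summing gives $|\var(J')|\geq1.95\cdot0.98\,|J'|\geq1.9|J'|$.
\end{proof}

\subsection{Refutations with Weakening}

With weakening, a line need not compute a subformula. All we use about such a line is that it is a short sum of products.

\begin{definition}[Block norm]
Let $\Pi=(A_1,\dots,A_p)$ be a partition of $X$ into blocks. It is \emph{balanced} if $|A_j|\leq2n/p$ for all $j$. A \emph{$\Pi$-product} is a function $g_1\cdots g_p$, where $g_j:\{0,1\}^{A_j}\to\mathbb C$ and $|g_j|\leq1$. For $f:\{0,1\}^X\to\mathbb C$, the \emph{block norm} $\|f\|_\Pi$ is the infimum of $\sum_i|\lambda_i|$ over all ways of writing $f=\sum_i\lambda_ig^{(i)}$ with $\Pi$-products $g^{(i)}$.
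\end{definition}

The block norm satisfies the triangle inequality and $\|ff'\|_\Pi\leq\|f\|_\Pi\|f'\|_\Pi$. Conjunctions of literals, such as $\overline C$, are $\Pi$-products. A \emph{certificate} for $F$ is a family of functions $(Q_C)_{C\in F}$ with
\[
\sum_{C\in F}\overline C\cdot Q_C=1\quad\text{on }\{0,1\}^X.
\]
Its \emph{$\Pi$-cost} is $\sum_C\|Q_C\|_\Pi$.

\begin{theorem}\label{thm:norm}
Let $k\geq3$, $\delta>0$ and $F\sim\calF_k(n,\delta n)$. For every large enough constant $p$ there is $\gamma>0$ such that, w.h.p., for every balanced partition $\Pi$ into $p$ blocks, all certificates for $F$ have $\Pi$-cost at least $2^{\gamma n}$.
\end{theorem}

The number of blocks has to depend on $\delta$, since at high density a large block contains an unsatisfiable subformula. Two lemmas connect the theorem to refutations. The second is the usual balancing argument for tree-like proofs~\cite{IPU94}, stopped early.

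\begin{restatable}[$\star$]{lemma}{normOfLines}\label{lem:lines}
If $f$ has an OBDD of size $s$ and $\Pi$ splits its order into $p$ intervals, then $\|f\|_\Pi$ and $\|1-f\|_\Pi$ are at most $s^p$. If $f$ is defined by a linear inequality, then both are $O(n\log n)$ for every $\Pi$.
\end{restatable}

\begin{restatable}[$\star$]{lemma}{balancing}\label{lem:balance}
Let $K\geq1$. Suppose $F$ has a tree-like semantic refutation with $\ell$ leaves in which every line $f$ satisfies $\|f\|_\Pi,\|1-f\|_\Pi\leq K$. Then, for every integer $q\geq1$, $F$ has a certificate of $\Pi$-cost at most $2^q(2K)^h$, where $h=\lceil\log_{3/2}(1+\ell/q)\rceil$.
\end{restatable}

\begin{proof}[Proof of Theorem~\ref{thm:main} (I) and (II)]
Fix $p$ and $\gamma$ as in Theorem~\ref{thm:norm}, and apply Lemma~\ref{lem:balance} with $q=\lfloor\gamma n/2\rfloor$. W.h.p., for every balanced $\Pi$, every refutation as in that lemma has $(2K)^h\geq2^{\gamma n/2}$. That is,
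\begin{equation}\label{eq:tradeoff}
\log(2K)\cdot\log(2+\ell/n)=\Omega(n).
\end{equation}
Consider a tree-like $\OBDD(\land,w)$ refutation whose largest OBDD has size $s$. Split its order into $p$ intervals of nearly equal length. By Lemma~\ref{lem:lines} we can take $K=s^p$, so $\log(2s)\cdot\log(2+\ell/n)=\Omega(n)$. The size of the refutation is at least $\max(s,\ell)$, which gives (I). In (II) we have $\ell\leq\delta n$, and hence $s=2^{\Omega(n)}$.
\end{proof}

\begin{corollary}\label{cor:other}
Let $k\geq3$, $\delta>0$ and $F\sim\calF_k(n,\delta n)$. The following hold w.h.p.
\begin{enumerate}[(a)]
\item Every tree-like semantic refutation of $F$ whose lines are linear inequalities has $2^{\Omega(n/\log n)}$ lines. This includes tree-like cutting planes with arbitrary coefficients.
\item Let $p$ be a large enough constant, and let $p$ players each see one block of an assignment, under any balanced partition. Every deterministic protocol that always announces a falsified clause broadcasts $\Omega(n)$ bits in the worst case.
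\end{enumerate}
\end{corollary}
\begin{proof}
For (a), use (\ref{eq:tradeoff}) with $K=O(n\log n)$. For (b), a protocol with $b$ bits has at most $2^b$ transcripts, and the indicator of each is a $\Pi$-product. Let $Q_C$ be the sum of the indicators of the transcripts that announce $C$. This is a certificate of cost at most $2^b$.
\end{proof}

We derive Theorem~\ref{thm:norm} from its dual form.

\begin{lemma}\label{lem:technical}
Let $\delta>0$ and $F\sim\calH_3(n,\delta n)$. For every large enough constant $p$ there is $\gamma>0$ such that the following holds w.h.p. For every balanced partition $\Pi$ into $p$ blocks, there is a linear functional $\calL$ on the functions $\{0,1\}^X\to\mathbb C$ with $\calL(1)=1$ and
\[
|\calL(\overline C\cdot g)|\leq2^{-\gamma n}\qquad\text{for every }C\in F\text{ and every $\Pi$-product }g.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
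We may draw $F$ from $\calH_k(n,\delta n)$. Keep three random literals of each clause $C$ and call the result $C'$. The clauses $C'$ form a formula distributed as $\calH_3(n,\delta n)$. Let $\calL$ be its functional. As $\overline C$ is $\overline{C'}$ times a conjunction of literals, every certificate for $F$ satisfies $1=\sum_C\calL(\overline C\,Q_C)\leq2^{-\gamma n}\sum_C\|Q_C\|_\Pi$.
\end{proof}

The next three sections prove Lemma~\ref{lem:technical}. We first describe the plan. The functional $\pE$ imitates a random assignment $z$ under which every clause is odd. It is reliable only at low degree, whereas a $\Pi$-product can have degree $n$. Adding noise to $z$ would suppress the high degrees, but ordinary noise falsifies clauses.

Some noise is harmless, because a clause needs only one true literal. Let every clause choose one true literal as its \emph{support}, and resample the variables that support no clause. For example, suppose $x_1$ occurs only in $x_1\lor x_2\lor x_3$ and $\neg x_1\lor x_4\lor x_5$, and let $z=(1,1,1,1,0)$. The second clause is supported by $x_4$. If the first chooses $x_2$ or $x_3$, then $x_1$ can take either value. This step has no analogue for parity constraints.

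To analyze this noise on one block, we enclose the block in a set of variables on which $\pE$ is a true expectation, and we cut that set into trees of constant size (Section~\ref{sec:trees}). On each tree the noise has a spectral gap. So every bounded function of the block becomes exponentially close to a function of low degree (Section~\ref{sec:free}). Finally we combine the blocks, using a different precision for each (Section~\ref{sec:technical}).

\section{From Small Blocks to Small Trees}\label{sec:trees}

In this section and the next, $F$ is a fixed $(r,1/10)$-sparse 3-CNF, and $d$ and $\pE$ are as in Section~\ref{sec:pseudo}.

\subsection{Closed Sets}

We close sets of variables under short paths, in the manner of~\cite{BCK15}.

\begin{definition}[Closed set]
An \emph{ear} of $Y\subseteq X$ is a path or a cycle $y_0,C_1,y_1,\dots,C_t,y_t$ in the incidence graph, with $1\leq t\leq5$, such that $y_0,y_t\in Y$, the other $y_i$ are not in $Y$, and no $C_i$ is in $F[Y]$. The set $Y$ is \emph{closed} if it has no ear.
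\end{definition}

The case $t=1$ says that, when $Y$ is closed, a clause outside $F[Y]$ has at most one variable in $Y$.

\begin{restatable}[$\star$]{lemma}{closureLemma}\label{lem:closure}
Every $Y_0\subseteq X$ with $|Y_0|\leq r/20$ is contained in a closed set $Y$ with $|Y|\leq19|Y_0|$. Moreover, $Y$ can be chosen inside every closed set that contains $Y_0$.
\end{restatable}

Let $\odd(Y)$ be the set of assignments to $Y$ under which all clauses of $F[Y]$ are odd.

\begin{lemma}\label{lem:marginal}
Let $Y$ be closed with $|Y|\leq d$. Then $|F[Y]|\leq|Y|$ and $\odd(Y)\neq\emptyset$. If $f$ depends only on $Y$, then $\pE[f]$ is the average of $f$ over $\odd(Y)$.
\end{lemma}
\begin{proof}
Any $r$ clauses span more than $|Y|$ variables. So $|F[Y]|<r$, and sparsity gives $|F[Y]|\leq|Y|\leq r/4$. By (\ref{eq:boundary}), the parity equations of $F[Y]$ are linearly independent. Thus $\odd(Y)$ is a nonempty affine space. For $S\subseteq Y$, the average of $\chi_S$ over this space is $b_J$ if $S=\partial J$ for some $J\subseteq F[Y]$, and is $0$ otherwise. It remains to show that $\partial J\subseteq Y$ and $|J|\leq r/4$ imply $J\subseteq F[Y]$.

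Suppose $J'=J\setminus F[Y]$ has $t>0$ clauses. Every variable of $J'$ outside $Y$ occurs at least twice in $J'$. Say $t_1$ clauses of $J'$ have one variable in $Y$, so the other $t-t_1$ have none. Two of the first kind cannot share a variable outside $Y$, as they would form an ear. So their $2t_1$ variables outside $Y$ are distinct, and each occurs in a clause of the second kind. Hence $2t_1\leq3(t-t_1)$, that is, $t_1\leq0.6t$. But then $|\var(J')|\leq t_1+(3t-t_1)/2\leq1.8t$, which contradicts sparsity.
\end{proof}

\subsection{Cutting a Closed Set into Pieces}

Let $W\subseteq Y$ be closed sets. The \emph{pieces} of $(Y,W)$ are the connected components of the incidence graph restricted to the variables in $Y\setminus W$ and the clauses in $F[Y]\setminus F[W]$.

\begin{lemma}\label{lem:pieces}
Let $\eta\in(0,1/10]$. Suppose $F$ is also $(an,\eta)$-sparse and its incidence graph has at most $\sqrt n$ cycles of length at most $2/\eta$. Let $Y$ be closed with $|Y|\leq\min(an,d/4)$. Then there is a closed $W\subseteq Y$ with
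\[
|W|\leq57\eta|Y|+38\sqrt n
\]
such that every piece of $(Y,W)$ is a tree with at most $2/\eta$ variables.
\end{lemma}
\begin{proof}
Consider the incidence graph restricted to $Y$ and $F[Y]$. It has at most $|Y|\leq an$ clauses. A component with $t$ clauses and $v$ variables has cycle rank $3t-(t+v)+1\leq\eta t+1$. If $t>1/\eta$, this is at most $2\eta t$. If $t\leq1/\eta$, the rank is at most $2$, and it is $0$ unless the component has a cycle of length at most $2/\eta$. The total cycle rank is therefore at most $2\eta|Y|+2\sqrt n$. Deleting a variable on a cycle lowers the rank, so that many deletions leave a forest.

Root each tree that has a variable at a variable. While some variable has at least $1/\eta$ variables in its subtree, take a deepest such variable, delete it, and set the rest of its subtree aside. This deletes at most $\eta|Y|$ variables. Each component set aside consists of a clause and at most two subtrees with fewer than $1/\eta$ variables each. Each component left at the end has fewer than $1/\eta$ variables.

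In all we deleted at most $3\eta|Y|+2\sqrt n$ variables. They lie in $Y$, and $|Y|\leq r/20$. Let $W\subseteq Y$ be their closure from Lemma~\ref{lem:closure}. Every piece is a subtree of one of the components above.
\end{proof}

\section{Freeing Variables}\label{sec:free}

Fix $Y$, $W$ and $\eta$ as in Lemma~\ref{lem:pieces}. Once values are substituted for the variables of $W$, each piece becomes a formula of the following kind.

\begin{definition}[Tree formula]
A \emph{tree formula} has a nonempty set of variables, and its incidence graph is a tree. Each clause consists of three literals, or of two literals and a constant $0$ or $1$. Clauses of the second kind are \emph{short}. The path between two distinct short clauses must pass through at least four other clauses.
\end{definition}

Indeed, a clause of a piece has at most one variable in $W$. Two short clauses with at most three clauses between them would give an ear of $W$.

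\subsection{The Odd Assignments of a Tree Are Connected}

An assignment of a tree formula is \emph{odd} if it makes all clauses odd, where the constant $1$ counts as a true literal. A variable is \emph{critical} if it provides the only true literal of some clause. Two odd assignments are \emph{neighbors} if no variable on which they differ is critical under both. We often use that a single clause cannot make a variable critical under both of its values.

\begin{lemma}\label{lem:connected}
The odd assignments of a tree formula form a nonempty connected graph under the neighbor relation.
\end{lemma}
\begin{proof}
We use induction on the number of clauses of the tree formula $K$. If $K$ has no clause, or is a single short clause, it has two odd assignments and they are neighbors.

Otherwise we look for a subtree $B$ with at least one clause and with a variable $u$, such that no other variable of $B$ occurs outside $B$, and such that:
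\begin{enumerate}[(i)]
\item for each value of $u$, the odd assignments of $B$ with that value form a nonempty connected graph;
\item $B$ has two neighboring odd assignments that differ on $u$, and $u$ is critical in $B$ under neither.
\end{enumerate}
This is enough. Remove $B$ except for $u$, and call the remaining tree formula $K'$. By (i), each odd assignment of $K'$ has odd extensions to $K$, and these are connected to each other. Take two neighbors in $K'$. If they agree on $u$, extend them in the same way. If they differ on $u$, extend them by the pair in (ii). In both cases the extensions are neighbors in $K$. So the claim for $K'$ implies the claim for $K$.

We use two types of subtrees. In the \emph{first type}, $B$ is one clause on $u$ and two variables that occur nowhere else. Each value of $u$ has two odd extensions, and they are neighbors. For (ii), give the three literals the values $(1,1,1)$ and $(0,1,0)$, with the literal of $u$ listed first.

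In the \emph{second type}, $B$ consists of a clause $C_1$ on $u,a_1,v_1$, a clause $C_2$ on $v_1,a_2,v_2$, and a short clause $C_3$ on $v_2,b$. Given the value of $u$, there is exactly one odd assignment for each of the patterns $111$, $100$, $010$, $001$ of the literals of $C_2$. Compare the first with any other. A variable on which they differ is not made critical by $C_2$ under either, and it occurs in at most one other clause. So they are neighbors, and (i) holds. For (ii), make the literals of $a_1$ and $a_2$ true. Two odd assignments remain, and they differ exactly on $u,v_1,v_2,b$. Only $C_3$ can make one of these four variables critical. So the two assignments are neighbors, and $u$ is critical under neither.

It remains to find a subtree of one of these types. If $K$ is a single clause that is not short, it is of the first type. So let $K$ have at least two clauses. Delete its variables of degree one to get a tree $T$ whose leaves are clauses. A leaf that is not short gives the first type.

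Suppose all leaves are short. There are two leaves whose connecting path has at most one node of degree at least $3$ in $T$. If $T$ is a path, take its ends. Otherwise root $T$ and take two leaves below a deepest node of degree at least $3$. The connecting path has at least six clauses, and so at least ten edges. Hence, from one of its ends $C_3$, the next four nodes $v_2,C_2,v_1,C_1$ all have degree $2$ in $T$. The clauses $C_1$ and $C_2$ are too close to $C_3$ to be short, so each has a variable of degree one in $K$. With $u$ the next node on the path, this is the second type.
\end{proof}

\subsection{Approximation by Low-Degree Functions}

Number the literals of each clause, and give each clause $C\in F$ an independent uniform \emph{coin} $\kappa_C\in\{1,2,3\}$. Suppose $C$ is odd under $z$. Its \emph{support} is its true literal if there is only one, and its $\kappa_C$-th literal if all three are true.

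For $z\in\odd(Y)$, a variable of $Y\setminus W$ is \emph{free} if it provides the support of no clause of $F[Y]$. Let $x$ be obtained from $z$ by giving the free variables independent uniform values. For $g:\{0,1\}^Y\to\mathbb C$, define
\[
Mg(z,\kappa)=\Ex[g(x)\mid z,\kappa]\quad\text{if }z\in\odd(Y),\qquad Mg(z,\kappa)=0\quad\text{otherwise}.
\]
The degree of a function of $(z,\kappa)$ means its largest degree in $z$ over all values of $\kappa$. Let $b(t)=\sum_{i\leq t}\binom ni2^i$.

The next proof uses the fact that a connected pair of finite random variables has correlation less than $1$, and that this bound tensorizes. Both facts are standard; see~\cite[Section~2]{Mossel10}.

\begin{lemma}\label{lem:approx}
There is $\rho\in(0,1)$, depending only on $\eta$, with the following property. For every integer $t\geq0$ there is a linear map $P$, from functions on $\{0,1\}^Y$ to functions of $z\in\{0,1\}^Y$ and $\kappa$, such that $P1=1$ and, whenever $|g|\leq1$:
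\begin{enumerate}[(a)]
\item $Pg$ has degree at most $|W|+2t/\eta$;
\item $|Pg|\leq b(t)$ everywhere;
\item $\Ex\,|Pg-Mg|^2\leq\rho^{2t}$, for uniform $z\in\odd(Y)$ and uniform $\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on the restriction $w\in\odd(W)$ of $z$. Each piece $K$ is now a tree formula. Let $z_K$ and $x_K$ be the restrictions of $z$ and $x$ to $K$, and let $\omega_K$ consist of $z_K$ and the coins of the clauses of $K$. Then $z_K$ is a uniform odd assignment of $K$, and the pairs $(\omega_K,x_K)$ are independent for different pieces.

Let $T_K:L^2(x_K)\to L^2(\omega_K)$ map $f$ to $\Ex[f(x_K)\mid\omega_K]$. It preserves constants and means. We claim that its norm on functions of mean zero is less than $1$. The difference $\|f\|_2^2-\|T_Kf\|_2^2$ is the expected conditional variance of $f$. Suppose it is zero. Then $f$ is constant on the possible outcomes $x_K$ of each $\omega_K$. One outcome is $z_K$ itself, so this constant is $f(z_K)$.

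Let $y,y'$ be neighboring odd assignments of $K$. Let $y^*$ agree with $y$ on the variables critical under $y$, and with $y'$ on all others. As $y,y'$ are neighbors, $y^*$ also agrees with $y'$ on the variables critical under $y'$. In each clause, $y$ and $y'$ differ on zero or two positions. So some position, possibly the constant, has the same value under both, and hence under $y^*$. Let the coin of the clause point to that position. With these coins, $y^*$ keeps all supports of $y$ true and all supports of $y'$ true. It is therefore a possible outcome of both, and $f(y)=f(y^*)=f(y')$. By Lemma~\ref{lem:connected}, $f$ is constant. The spaces have finite dimension, so the claim follows. Up to renaming, there are finitely many tree formulas with at most $2/\eta$ variables. Hence one $\rho\in(0,1)$ bounds all these norms.

We now use the orthogonal decomposition of functions on a product space~\cite[Section~8.3]{ODonnell14}. For a set $S$ of pieces, the $S$-component of a function is its projection on the tensor product of the mean-zero functions for $K\in S$ and the constants for $K\notin S$. Given $w$, we have $M=\bigotimes_KT_K$. So $M$ maps the component $g_S$ to the component $(Mg)_S$, and $\|(Mg)_S\|_2\leq\rho^{|S|}\|g_S\|_2$. Define
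\[
Pg=\sum_{|S|\leq t}(Mg)_S.
\]
By orthogonality, $\|Pg-Mg\|_2^2\leq\rho^{2t}\|g\|_2^2\leq\rho^{2t}$. Averaging over $w$ gives (c).

It remains to define $Pg$ outside $\odd(Y)$. The component
\[
(Mg)_S=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\,\Ex\big[Mg\mid w,(\omega_K)_{K\in S'}\big]
\]
depends only on $w$ and $(\omega_K)_{K\in S}$, and its modulus is at most $2^{|S|}$. Set it to $0$ when $z_K$ is not odd for some $K\in S$. When $w\notin\odd(W)$, set $Pg=g(0,\dots,0)$. Then $P$ is linear and $P1=1$ everywhere. Each term depends on at most $|W|+2t/\eta$ variables, which gives (a). There are at most $n$ pieces, which gives (b).
\end{proof}

\section{Proof of Lemma~\ref{lem:technical}}\label{sec:technical}

\subparagraph*{Choice of the constants.}
Take $a_0$ from Lemma~\ref{lem:random}(a) for the value $1/10$. Let $r=\lfloor a_0n\rfloor$ and $d=r/10$. Choose $\eta\in(0,1/10]$ with
\[
57\cdot19\,(1+6\delta)\,\eta\leq a_0/100.
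\]
For this $\eta$, take $a$ from Lemma~\ref{lem:random}(a) and $\rho$ from Lemma~\ref{lem:approx}. Let $\varepsilon=\min(a,a_0/50)/57$, and take $\beta$ from Lemma~\ref{lem:random}(b). Let $p$ be any constant with $2/p\leq\min(\beta,\varepsilon)$.

W.h.p., $F$ has these three properties and at most $\sqrt n$ cycles of length at most $2/\eta$. Fix such an $F$. The rest of the proof is deterministic, so it applies to every balanced partition $\Pi=(A_1,\dots,A_p)$.

Add to $A_j$ the variables of all clauses that meet it. The resulting set has at most $3\varepsilon n\leq r/20$ variables. Let $Y_j$ be its closure from Lemma~\ref{lem:closure}. Then $|Y_j|\leq57\varepsilon n\leq\min(an,d/4)$. A clause meets at most three blocks and adds at most two variables to each, so $\sum_j|Y_j|\leq19(1+6\delta)n$. Let $W_j\subseteq Y_j$ be given by Lemma~\ref{lem:pieces}. By the choice of $\eta$,
\begin{equation}\label{eq:W}
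\sum_j|W_j|\leq a_0n/100+38p\sqrt n\leq d/8.
\end{equation}

Next we choose the precisions. The function $(2e/\tau)^\tau$ is increasing on $(0,1]$ and tends to $1$ as $\tau\to0$. So there are constants $1\geq\tau_1\geq\dots\geq\tau_p>0$ with
\[
2p\tau_1/\eta\leq a_0/100\qquad\text{and}\qquad(2e/\tau_{j+1})^{p\tau_{j+1}}\leq\rho^{-\tau_j/2}\quad\text{for }j<p.
\]
Let $t_j=\lfloor\tau_jn\rfloor$. Since $b(t_j)\leq(2e/\tau_j)^{\tau_jn}$, we get
\begin{equation}\label{eq:errors}
e_j:=\rho^{t_j}\prod_{i>j}b(t_i)\leq\rho^{\tau_jn/2-1}\leq\rho^{\tau_pn/2-1}.
\end{equation}

\subparagraph*{The functional.}
Let $M_j$ and $P_j$ be the maps of Section~\ref{sec:free} for $Y_j$, $W_j$ and $t_j$. All blocks use the same coins. We view a function of $A_j$ as a function of $Y_j$, and a function of $Y_j$ as a function of $X$. For a function of $(z,\kappa)$, let $\pE$ act on $z$ and then average over $\kappa$. For $g_j:\{0,1\}^{A_j}\to\mathbb C$, define
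\[
\calL(g_1\cdots g_p)=\pE\big[(P_1g_1)\cdots(P_pg_p)\big].
\]
The right-hand side is linear in each $g_j$. The space of functions on $\{0,1\}^X$ is the tensor product of the spaces for the blocks, so this defines a linear functional on it. As $P_j1=1$, we have $\calL(1)=1$.

For $f(z,\kappa)$ of degree at most $d$, let $N(f)=\pE[|f|^2]^{1/2}$. By Lemma~\ref{lem:psd} and the Cauchy--Schwarz inequality, $N$ is a seminorm and $|\pE[f]|\leq N(f)$.

\begin{claim}\label{claim:peel}
Let $h$ depend on $\kappa$ and on a set of at most $d/4$ variables, with $|h|\leq B$ everywhere. If $f$ has degree at most $3d/4$, then $N(hf)\leq B\cdot N(f)$.
\end{claim}
\begin{claimproof}
The function $h'=\sqrt{B^2-|h|^2}$ depends on the same variables, so $h'f$ has degree at most $d$. By Lemma~\ref{lem:psd}, $B^2N(f)^2-N(hf)^2=\pE[|h'f|^2]\geq0$.
\end{claimproof}

\subparagraph*{Falsified clauses.}
Fix $C\in F$ and a $\Pi$-product $g$. Multiply each negated literal of $C$ into the factor of its block. Then $\overline C\cdot g=g_1\cdots g_p$, where $|g_j|\leq1$ and $g_j$ vanishes whenever a literal of $C$ with its variable in $A_j$ is true. Write
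\[
R_j=(P_jg_j)\cdots(P_pg_p),\qquad R_{p+1}=1,\qquad D_j=P_jg_j-M_jg_j.
\]
By Lemma~\ref{lem:approx}(a), (\ref{eq:W}) and the choice of $\tau_1$, the degrees of the $P_jg_j$ sum to at most $d/4$. Each of $P_jg_j$, $M_jg_j$ and $D_j$ depends only on $\kappa$ and on the at most $d/4$ variables of $Y_j$. Every product below therefore has degree at most $3+d/2\leq3d/4$, and Claim~\ref{claim:peel} applies to it. As $Y_j$ is closed, Lemmas~\ref{lem:marginal} and~\ref{lem:approx}(c) give $N(D_j)\leq\rho^{t_j}$.

For $i\in\{1,2,3\}$, let $s_i(z,\kappa)$ be the indicator that $C$ is odd and is supported by its $i$-th literal. Let $s_0=1-s_1-s_2-s_3$. These four functions depend only on $\kappa$ and $\var(C)$.

\begin{claim}\label{claim:support}
We have $N(s_0R_1)=0$, and $N(s_iR_1)\leq e_1+\dots+e_p$ for $i\in\{1,2,3\}$.
\end{claim}
\begin{claimproof}
The function $s_0=(1-b_C\chi_{\var(C)})/2$ is $0/1$-valued and $\pE[s_0]=0$. So $N(s_0)=0$. Removing the factors of $R_1$ one at a time with Claim~\ref{claim:peel} gives $N(s_0R_1)=0$.

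Now let $i\geq1$. For every $j$, the triangle inequality gives
\[
N(s_iR_j)\leq N\big(s_i\,(M_jg_j)\,R_{j+1}\big)+N\big(s_i\,D_j\,R_{j+1}\big).
\]
In the last term, remove $s_i$ and the factors of $R_{j+1}$ using Claim~\ref{claim:peel} and Lemma~\ref{lem:approx}(b). This bounds the term by $N(D_j)\prod_{l>j}b(t_l)\leq e_j$. The first term on the right is at most $N(s_iR_{j+1})$, because $|M_jg_j|\leq1$.

Let $A_{j^*}$ be the block that contains the variable of the $i$-th literal. We show that $s_i\cdot M_{j^*}g_{j^*}$ is identically zero. Suppose $s_i=1$ and the restriction of $z$ to $Y_{j^*}$ is in $\odd(Y_{j^*})$, as otherwise one factor is zero. By construction $C\in F[Y_{j^*}]$. Its support is not free, so the $i$-th literal is still true after resampling. Hence $g_{j^*}$ vanishes on every outcome.

So the first term on the right is zero for $j=j^*$. Chaining the inequalities for $j=1,\dots,j^*$ proves the claim.
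\end{claimproof}

By Claim~\ref{claim:support} and (\ref{eq:errors}),
\[
|\calL(\overline C\cdot g)|=|\pE[R_1]|\leq N(R_1)\leq\sum_{i=0}^3N(s_iR_1)\leq3p\,\rho^{\tau_pn/2-1}.
\]
For large $n$ this is at most $2^{-\gamma n}$ with $\gamma=\tau_p\log(1/\rho)/4$. This constant depends only on $\delta$ and $p$, so Lemma~\ref{lem:technical} is proved. \qed

\section{Discussion and Future Work}

The main case left open is dag-like $\OBDD(\land,w)$. Theorem~\ref{thm:norm} makes no assumption on the shape of a proof, but Lemma~\ref{lem:balance} needs a tree to produce a cheap certificate. The same lemma is responsible for the exponent $\sqrt n$ in Theorem~\ref{thm:main}~(I). By (\ref{eq:tradeoff}), a tree-like refutation with polynomially many lines already needs an OBDD of size $2^{\Omega(n/\log n)}$. We conjecture that all tree-like refutations have size $2^{\Omega(n)}$. One approach would be to make $\calL$ nonnegative, up to an exponentially small error, on nonnegative $\Pi$-products.

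A second direction is to combine quantifier elimination with reordering during the run, as in the algorithms of~\cite{IKRS20}. Neither of our arguments covers this. Projected lines are no longer subformulas, and the functional $\calL$ is built for one partition.

Finally, our constants decrease very quickly with $\delta$, and we have not tried to optimize them. Explicit bounds on the gap $1-\rho$ in Lemma~\ref{lem:approx} would be a first step towards densities that grow with $n$.

\begin{thebibliography}{99}

\bibitem{AKV04} A. Atserias, P. G. Kolaitis, and M. Y. Vardi. Constraint propagation as a proof system. In \emph{CP}, 2004.

\bibitem{BCK15} B. Barak, S. O. Chan, and P. K. Kothari. Sum of squares lower bounds from pairwise independence. In \emph{STOC}, 2015.

\bibitem{BM26} C. Berkholz and M. Micun. Proof systems based on structured circuits. arXiv:2605.12378, 2026.

\bibitem{BIKRS21} S. Buss, D. Itsykson, A. Knop, A. Riazanov, and D. Sokolov. Lower bounds on OBDD proofs with several orders. \emph{ACM Trans. Comput. Log.}, 2021.

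\bibitem{CS88} V. Chv\'atal and E. Szemer\'edi. Many hard examples for resolution. \emph{J. ACM}, 1988.

\bibitem{dCLL26} A. de Colnet, A. Laarman, and J. H. Lee. The compilability thresholds of 2-CNF to OBDD. In \emph{SAT}, 2026. arXiv:2603.15463.

\bibitem{dCM22} A. de Colnet and S. Mengel. Lower bounds on intermediate results in bottom-up knowledge compilation. In \emph{AAAI}, 2022.

\bibitem{dREGR26} S. F. de Rezende, D. Engstr\"om, Y. Ghannane, and K. Risse. Superpolynomial length lower bounds for tree-like semantic proof systems with bounded line size. arXiv:2604.28172, 2026.

\bibitem{dRPR23} S. F. de Rezende, A. Potechin, and K. Risse. Clique is hard on average for unary Sherali--Adams. In \emph{FOCS}, 2023.

\bibitem{FPPR22} N. Fleming, D. Pankratov, T. Pitassi, and R. Robere. Random $\Theta(\log n)$-CNFs are hard for cutting planes. \emph{J. ACM}, 2022.

\bibitem{FX13} L. Friedman and Y. Xu. Exponential lower bounds for refuting random formulas using ordered binary decision diagrams. In \emph{CSR}, 2013. ECCC TR13-018.

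\bibitem{Grigoriev01} D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theor. Comput. Sci.}, 2001.

\bibitem{HLV18} E. Haramaty, C. H. Lee, and E. Viola. Bounded independence plus noise fools products. \emph{SIAM J. Comput.}, 2018.

\bibitem{HP17} P. Hrube\v{s} and P. Pudl\'ak. Random formulas, monotone circuits, and interpolation. In \emph{FOCS}, 2017.

\bibitem{IPU94} R. Impagliazzo, T. Pitassi, and A. Urquhart. Upper and lower bounds for tree-like cutting planes proofs. In \emph{LICS}, 1994.

\bibitem{IKRS20} D. Itsykson, A. Knop, A. Romashchenko, and D. Sokolov. On OBDD-based algorithms and proof systems that dynamically change the order of variables. \emph{J. Symb. Log.}, 2020.

\bibitem{Krajicek08} J. Kraj\'{\i}\v{c}ek. An exponential lower bound for a constraint propagation proof system based on ordered binary decision diagrams. \emph{J. Symb. Log.}, 2008.

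\bibitem{Mossel10} E. Mossel. Gaussian bounds for noise correlation of functions. \emph{Geom. Funct. Anal.}, 2010.

\bibitem{MTT61} S. Muroga, I. Toda, and S. Takasu. Theory of majority decision elements. \emph{J. Franklin Inst.}, 1961.

\bibitem{ODonnell14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{PV05} G. Pan and M. Y. Vardi. Symbolic techniques in satisfiability solving. \emph{J. Autom. Reason.}, 2005.

\bibitem{RSSY25} A. Riazanov, A. Sofronova, D. Sokolov, and W. Yuan. Searching for falsified clause in random $(\log n)$-CNFs is hard for randomized communication. In \emph{APPROX/RANDOM}, 2025.

\bibitem{Schoenebeck08} G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In \emph{FOCS}, 2008.

\bibitem{Segerlind07} N. Segerlind. Nearly-exponential size lower bounds for symbolic quantifier elimination algorithms and OBDD-based proofs of unsatisfiability. arXiv:cs/0701054, 2007.

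\bibitem{Sokolov20} D. Sokolov. (Semi)algebraic proofs over $\{\pm1\}$ variables. In \emph{STOC}, 2020.

\bibitem{Sokolov24} D. Sokolov. Random $(\log n)$-CNF are hard for cutting planes (again). In \emph{STOC}, 2024.

\end{thebibliography}

\section{Appendix -- Proofs}

\randomProperties*
\begin{proof}
(a) Let $a\leq1/2$, $1\leq t\leq an$ and $v=\lfloor(2-\eta)t\rfloor$. The probability that some $t$ clauses lie within some $v$ variables is at most
\[
\binom{\delta n}{t}\binom nv\Big(\frac vn\Big)^{3t}
\leq\Big(\frac{e\delta n}{t}\Big)^t\Big(\frac{en}{t}\Big)^{(2-\eta)t}\Big(\frac{2t}{n}\Big)^{3t}
\leq\big(8e^3\delta\,(t/n)^\eta\big)^t.
\]
Choose $a$ with $8e^3\delta a^\eta\leq1/2$. The $t$-th term is then at most $2^{-t}$, and it tends to $0$ for each fixed $t$. So the sum over $t$ tends to $0$.

(b) A clause meets a given set of $\lfloor\beta n\rfloor$ variables with probability at most $k\beta$. For $k\beta<1$, a union bound over sets of variables and sets of clauses bounds the failure probability by $2^n2^{\delta n}(k\beta)^{\varepsilon n}$. This tends to $0$ when $\beta$ is small enough.

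(c) A clause contains two given variables with probability at most $k^2/n^2$. The expected number of cycles through exactly $t$ clauses is thus at most $(\delta n)^tn^t(k^2/n^2)^t=(\delta k^2)^t$. Sum over $t\leq\ell/2$ and apply Markov's inequality.
\end{proof}

\positivity*
\begin{proof}
For sets $S,T$ of size at most $d$, write $S\sim T$ if $S\triangle T=\partial J$ for some $J$ with $|J|\leq r/4$. Suppose $J$ witnesses $S\sim T$ and $J'$ witnesses $T\sim U$. Then $|J\triangle J'|\leq r/2$, and $\partial(J\triangle J')=S\triangle U$ has size at most $r/5$. By (\ref{eq:boundary}), $|J\triangle J'|\leq r/4$. So $\sim$ is an equivalence relation. Since $b_{J\triangle J'}=b_Jb_{J'}$, we also have $\pE[\chi_{S\triangle U}]=\pE[\chi_{S\triangle T}]\,\pE[\chi_{T\triangle U}]$ within a class.

Fix a representative $T$ of each class, and let $\sigma_S=\pE[\chi_{S\triangle T}]$ for $S$ in that class. Then $\pE[\chi_S\chi_U]$ is $\sigma_S\sigma_U$ if $S\sim U$ and $0$ otherwise. For $f=\sum_Sf_S\chi_S$ this gives
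\[
\pE[|f|^2]=\sum_{\text{classes }\mathcal C}\Big|\sum_{S\in\mathcal C}\sigma_Sf_S\Big|^2\geq0.\qedhere
\]
\end{proof}

\fewIrregular*
\begin{proof}
Call a variable \emph{bad} if it has degree more than $\Delta$ or lies on a cycle of length at most $6$. A ball that is not a tree contains such a cycle. So every clause that is not $\Delta$-regular is within distance $3$ of a bad variable.

Apply Lemma~\ref{lem:random}(b) to $\varepsilon$ to get $\beta_1$, and to $\beta_1/k$ to get $\beta_2$. By Lemma~\ref{lem:random}(c), w.h.p.\ there are at most $k\delta n/\Delta+3\sqrt n$ bad variables. This is at most $\beta_2n$ for a large enough constant $\Delta$. The bad variables are then met by at most $\beta_1n/k$ clauses. These clauses have at most $\beta_1n$ variables, which are met by at most $\varepsilon n$ clauses.
\end{proof}

\normOfLines*
\begin{proof}
List the intervals $A_1,\dots,A_p$ in order. For an assignment, let $u_j$ be the first node on its path that does not test a variable of $A_1\cup\dots\cup A_j$. So $u_0$ is the source and $u_p$ is a sink. The node $u_j$ is determined by $u_{j-1}$ and the values on $A_j$. Hence the indicator of each sequence $(u_1,\dots,u_p)$ is a $\Pi$-product. Both $f$ and $1-f$ are sums of at most $s^p$ such indicators.

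By~\cite{MTT61}, every linear inequality is equivalent on $\{0,1\}^n$ to one of the form $\lambda(x)\geq0$, where $\lambda$ is affine with integer coefficients of modulus $2^{O(n\log n)}$. Take an integer $q=2^{O(n\log n)}$ with $q>2\max_x|\lambda(x)|$. Then $f(x)=\mathbf 1_I(\lambda(x)\bmod q)$ for an interval $I\subseteq\mathbb Z_q$. Fourier expansion over $\mathbb Z_q$ gives
\[
f(x)=\sum_{\xi=0}^{q-1}c_\xi\,e^{2\pi i\xi\lambda(x)/q},
\]
with $|c_0|\leq1$. Summing a geometric series gives $|c_\xi|\leq1/(2\min(\xi,q-\xi))$ for $\xi\neq0$. Each exponential is a $\Pi$-product. So $\|f\|_\Pi=O(\log q)$, and $\|1-f\|_\Pi\leq1+\|f\|_\Pi$.
\end{proof}

\balancing*
\begin{proof}
We build a decision tree that queries lines of the refutation on an unknown assignment. It maintains a line $v$ known to be false, at first the root. A leaf in the subtree of $v$ is \emph{live} if no line on the path from $v$ to it has been found true. A false line that is not a leaf has a false premise, so some live leaf is false.

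Suppose there are $\lambda>q$ live leaves. Walk down from $v$, always to a premise with the most live leaves in its subtree. Stop at the first line $u$ with at most $2\lambda/3$ of them. Such a line exists because $\lambda\geq2$, and it has more than $\lambda/3$ of them. Query $u$, and replace $v$ by $u$ if it is false. For either answer, at most $2\lambda/3$ leaves remain live. After at most $h$ queries, at most $q$ leaves are live.

The decision tree has at most $2^h$ branches. Their indicators sum to $1$, and each has block norm at most $K^h$. Let $I$ be the indicator of a branch, and let $C_1,\dots,C_{q'}$ with $q'\leq q$ be its live clauses. One of these is false whenever $I=1$, so
\[
I=\sum_{i=1}^{q'}\overline{C_i}\cdot I\prod_{j<i}(1-\overline{C_j}).
\]
The multiplier of $\overline{C_i}$ has block norm at most $K^h2^{i-1}$. Summing over $i$ and over all branches gives a certificate of cost at most $2^q(2K)^h$.
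\end{proof}

\closureLemma*
\begin{proof}
The empty set is closed, so assume $Y_0\neq\emptyset$. Start with $Y=Y_0$. While $Y$ has an ear, add to $Y$ all variables of its clauses. An ear with $t$ clauses adds at most $2t-1\leq9$ variables, and its clauses enter $F[Y]$. After $s$ steps we have used $T\leq5s$ distinct clauses, and they lie within a set of at most $|Y_0|+2T-s$ variables.

Suppose the process reaches $s=2|Y_0|+1$. Then $T\leq15|Y_0|\leq r$, and sparsity gives $1.9T\leq|Y_0|+2T-s$. So $s\leq|Y_0|+T/10\leq|Y_0|+s/2$, a contradiction. The process therefore stops within $2|Y_0|$ steps, and $|Y|\leq19|Y_0|$.

Let $Y'$ be a closed set that contains the current $Y$. Suppose an ear of $Y$ has a clause outside $F[Y']$. Follow the ear from this clause in both directions until the first variable of $Y'$. The segment obtained is an ear of $Y'$, which is impossible. So every step stays inside $Y'$.
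\end{proof}

\end{document}
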